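\documentclass[11pt]{article}
\usepackage[letterpaper,margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm,xspace}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}{Definition}[section]

\newcommand{\LOCAL}{\ensuremath{\mathsf{LOCAL}}\xspace}
\newcommand{\SLOCAL}{\ensuremath{\mathsf{SLOCAL}}\xspace}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Past}{\operatorname{Past}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\runin}[1]{\medskip\noindent\textbf{#1:}}
\newcommand{\restated}[2]{\medskip\noindent
  \textbf{Theorem~\ref{#1} (restated).} \emph{#2}\smallskip}

\begin{document}

\title{On the Cost of Simulating Sequential Local Algorithms}
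\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
  This paper studies how many rounds the \LOCAL model needs to execute an
  algorithm of the sequential \SLOCAL model of Ghaffari, Kuhn, and Maus
  [STOC~'17]. They proved that a polylogarithmic overhead is achievable
  deterministically if and only if local splitting has a deterministic
  polylogarithmic-time algorithm. Both statements are now known to hold,
  and the best overhead is $\log^2 n\cdot\poly\log\log n$, due to Ghaffari
  and Grunau [FOCS~'24].

  We reduce the deterministic overhead to $O(\log^2 n)$, which equals the
  best bound known with randomization. The main step is a short algorithm
  that, for every $2\le\beta\le n$, computes a network decomposition with
  strong diameter $O(\log_\beta n)$ and $O(\beta\log n)$ colors in
  $O(\log^2 n/\log\beta)$ rounds. In particular, a decomposition with
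  polylogarithmic parameters can be found in $o(\log^2 n)$ rounds. The same
  method gives conflict-free multicolorings in $O(\log n)$ rounds.

  We also show that the overhead cannot be close to logarithmic. There is a
  locally checkable problem with \SLOCAL locality $1$ that requires
  $\log^{3/2-o(1)}n$ rounds in the \LOCAL model, even with shared
  randomness.
\end{abstract}

\section{Introduction \& Related Work}

In the \LOCAL model~\cite{Lin92}, the nodes of an $n$-node graph exchange
messages of unbounded size with their neighbors in synchronous rounds. Many
of the problems studied in this model have a simple greedy solution, which
visits the nodes one after another and looks only at the vicinity of the
current node. Ghaffari, Kuhn, and Maus~\cite{GKM17} formalized such
solutions as \SLOCAL algorithms. Their main theorems state that local
splitting is \emph{complete}: if it can be solved deterministically in
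$\poly\log n$ rounds, then so can every problem of polylogarithmic \SLOCAL
locality. They proved the same for network decomposition, low diameter
ordering, and conflict-free multicoloring.

\runin{Known Upper Bounds}
Rozho\v{n} and Ghaffari~\cite{RG20} made the conclusion unconditional by
computing a network decomposition in $\poly\log n$ deterministic rounds.
Since then, the question has been the size of the \emph{overhead}, that is,
the factor by which the number of rounds exceeds the \SLOCAL locality.
After improvements in \cite{GGR21,GGH23}, Ghaffari and Grunau~\cite{GG24}
reached $\widetilde O(\log^2 n)$, where $\widetilde O$ hides
$\poly\log\log n$ factors. To our knowledge this is still the best
deterministic bound; see \cite{CD26} for a recent adaptation of their
algorithm. With randomization, the decomposition of Linial and
Saks~\cite{LS93} gives overhead $O(\log^2 n)$.

\runin{Known Lower Bounds}
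Greedy coloring~\cite{GKK09} and maximal independent set~\cite{KS26} have
\SLOCAL locality $1$ and need $\Omega(\log n/\log\log n)$ rounds; see also
the survey~\cite{Roz24}. We are not aware of an earlier superlogarithmic
lower bound on the overhead. It is known that in some graphs, the diameter
times the number of colors of every network decomposition is
$\log^{2-o(1)}n$ or more~\cite{LS93,GG24}. This limits the standard
simulation, but it says nothing about other methods.

\subsection{Sequential Local Computations}

Let $\LOCAL(t)$ and $\SLOCAL(t)$ be the classes of problems that can be
solved deterministically in $t$ rounds and with sequential locality $t$,
respectively. Our main theorem closes the gap between the deterministic and
the randomized bound on the overhead.

\begin{theorem}\label{thm:main}
  For every $r=r(n)\ge1$, we have
  $\SLOCAL(r)\subseteq\LOCAL\big(O(r\log^2 n)\big)$.
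\end{theorem}

The gain over \cite{GG24} is a $\poly\log\log n$ factor. Our second theorem
raises the exponent of the lower bound from $1$ to $3/2$.

\begin{theorem}\label{thm:separation}
  There is a problem in $\SLOCAL(1)$ whose solutions can be verified in one
  round and which requires
  $\Omega\big(\log^{3/2}n/(\log\log n)^{5/2}\big)$ rounds in the \LOCAL
  model. This holds even for algorithms that use shared randomness and only
  need to succeed with probability greater than $1/n$.
\end{theorem}

The problem in Theorem~\ref{thm:separation} has unbounded degrees and
labels. We do not determine where between $3/2$ and $2$ the true exponent
of the overhead lies.

\subsection{Problem Definitions and Results}

We next go through the four complete problems of \cite{GKM17} and state our
bound for each.

\begin{definition}[\textbf{Network Decomposition} \cite{AGLP89}]
  A \emph{strong $(D,C)$-decomposition} of a graph partitions its nodes
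  into clusters and gives each cluster one of $C$ colors. Every cluster
  must induce a subgraph of diameter at most $D$, and no edge may join two
  clusters of the same color.
\end{definition}

\begin{theorem}\label{thm:decomposition}
  For every $2\le\beta\le n$, a strong
  $\big(O(\log_\beta n),O(\beta\log n)\big)$-decomposition can be computed
  deterministically in $O(\log^2 n/\log\beta)$ rounds.
\end{theorem}

For $\beta=2$, we get the parameters of \cite{GG24} in $O(\log^2 n)$
rounds. For $\beta=\log^{\varepsilon}n$ with a constant $\varepsilon>0$, we
get $O(\log^{1+\varepsilon}n)$ colors and diameter $O(\log n/\log\log n)$
in $O(\log^2 n/\log\log n)$ rounds.

\begin{definition}[\textbf{Low Diameter Ordering} \cite{GKM17}]
  A total order on the nodes of $G$ is a \emph{$D$-diameter ordering} if
  the endpoints of every increasing path are at distance at most $D$ in
  $G$.
\end{definition}

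\begin{theorem}\label{thm:ordering}
  An $O(\log^2 n)$-diameter ordering can be computed deterministically in
  $O(\log^2 n)$ rounds. For every large $n$, there is an $n$-node graph on
  which every ordering has diameter
  $\Omega\big(\log^{3/2}n/(\log\log n)^{5/2}\big)$.
\end{theorem}

\begin{definition}[\textbf{Local Splitting} \cite{GKM17}]
  Let $B$ be a bipartite graph with sides $U$ and $V$. A red/blue coloring
  of $V$ is a \emph{$\lambda$-local splitting} if every $u\in U$ sees each
  color at least $\lfloor\lambda\deg(u)\rfloor$ times. It is a \emph{weak
  local splitting} if every $u\in U$ sees both colors.
\end{definition}

\begin{theorem}\label{thm:splitting}
  For every constant $0<\varepsilon<1/2$ there is a constant $c$ with the
  following property. If all degrees in $U$ are at least a known value
  $\delta\ge c\log^2 n$, then a $(1/2-\varepsilon)$-local splitting, and
  thus a weak one, can be computed deterministically in
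  $O\big(\log^2 n/\log(\delta/\log^2 n)\big)$ rounds.
\end{theorem}

This is $O(\log^2 n)$ in the whole degree range of the completeness
theorems of \cite{GKM17}, and it is $o(\log^2 n)$ as soon as
$\delta=\omega(\log^2 n)$. The degrees in $V$ are unrestricted.

\begin{definition}[\textbf{Conflict-Free Multicoloring}, see \cite{GKM17}]
  An assignment of nonempty color sets to the nodes of a hypergraph is
  \emph{conflict-free} if in every hyperedge, some color belongs to exactly
  one node.
\end{definition}

\begin{theorem}\label{thm:conflictfree}
  In every hypergraph with $\poly n$ hyperedges, a conflict-free
  multicoloring with $O(\log^2 n)$ colors can be computed deterministically
  in $O(\log n)$ rounds.
\end{theorem}

\subsection{Implications on Derandomization}

Ghaffari, Harris, and Kuhn~\cite{GHK18} proved that a problem lies in
$\SLOCAL(O(r))$ if it has an $r$-round randomized algorithm that succeeds
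with high probability and its solutions can be verified deterministically
in $r$ rounds. Together with Theorem~\ref{thm:main}, this gives the
following.

\begin{corollary}
  Every such problem has a deterministic algorithm with $O(r\log^2 n)$
  rounds.
\end{corollary}

\section{Computational Models and Notation}

\runin{Distributed Local Algorithms}
All nodes know a number $N$ with $n\le N\le\poly n$, and they have distinct
identifiers in $\{1,\dots,N\}$. Local computation is free. For hypergraphs,
$N$ also bounds the number of hyperedges, hyperedges are nonempty, and two
nodes can communicate if they share a hyperedge.

\runin{Sequential Local Algorithms}
An \SLOCAL algorithm with locality $r$ receives the nodes in an order chosen
by an adversary. The state of a node initially consists of its input. When
$v$ arrives, the algorithm reads the $r$-hop neighborhood of $v$ with its
current states, and then writes the state and the output of $v$. The result
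must be correct for every order.

\runin{Notation}
Logarithms are binary unless a base is given. In the graph $G^r$, two nodes
are adjacent if their distance in $G$ is at most $r$. For a function
$\varphi$ on nodes and a node set $S$, we write
$\varphi(S)=\sum_{u\in S}\varphi(u)$. Our constants are large, and we make
no attempt to optimize them.

\section{Overview of the Proofs}

\subsection{The Upper Bounds}

As in the randomized clusterings of \cite{LS93,MPX13,EN16}, each potential
center has a head start, and a node prefers the center with the best head
start minus distance. Following \cite{GGH23}, we raise the head starts in
$O(\log n)$ derandomized steps. In \cite{GGH23}, one such sequence of steps
yields one color class. In \cite{GG24}, the color classes share work
through a recursion.

We obtain all color classes from a single sequence. A node writes its
preferences as a vector $w$ of exponential weights, and its potential is
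$\|w\|_1/\|w\|_2$. If no entry dominates $\|w\|_2$, then multiplying a
sparse random set of entries by a large constant reduces the expected
potential by a constant factor. If some entry dominates, then the favorite
center has few rivals, and the node can usually be clustered at once. In
both cases the total potential drops by a constant factor. Hence no node is
left after $O(\log n)$ steps, and each step can afford a \emph{constant}
relative error.

The analysis of a step involves only pairs of centers. We can therefore
derandomize it by conditional expectations along a weighted defective
coloring, as in \cite{KS18,GK21,FGG23}, and $O(1)$ colors suffice.
Computing this coloring afresh in each step would cost a $\log^* n$ factor.
Instead we maintain a hierarchy of colorings and renew the $i$-th one every
$2^i$ steps. The idea of renewing more accurate objects less often is taken
from \cite{GG24}, where it is applied to the bits of the head starts.

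\subsection{The Lower Bound}

The hard graph is a fine grid in a cube in $\R^d$, where
$d=\Theta(\log n/\log\log n)$ and points at small Euclidean distance are
adjacent. Given an ordering, we map each node to the center of the smallest
ball that contains all nodes on which it depends. Within a clique these
sets are nested, which forces the centers to lie near low-dimensional
subspaces. If all dependencies are much shorter than $d^{3/2}/\log d$, then
a Lipschitz interpolation of this map shrinks volumes by more than a factor
$2^d$. But it moves each point only slightly, so its image covers the middle
of the cube, a contradiction. Linial and Saks~\cite{LS93} already used
topology for lower bounds on decompositions, and our last step follows the
usual proof of Besicovitch's volume inequality.

\section{Isolating a Leader}\label{sec:isolation}

All our algorithms use the following process. Let $H$ be a bipartite graph
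between a set $U$ of \emph{clients} and a set $V$ of \emph{candidates},
where $|U|,|V|\le N$ and the candidates have distinct identifiers in
$\{1,\dots,N\}$. Each client $u$ has a nonempty neighborhood $\Gamma(u)$
and knows a weight $w_0(u,v)>0$ for each $v\in\Gamma(u)$. A parameter $K$
with $1\le K\le N^2$ is known to all. Put
\[
  b=2^{10},\qquad T=\lfloor 2\log N\rfloor+1 .
\]

The process has phases $t=0,\dots,T-1$. Candidate $v$ holds a multiplier
$y_t(v)$, where $y_0(v)=1$ and $y_{t+1}(v)\in\{y_t(v),\,b\,y_t(v)\}$. Let
$w_t(u,v)=w_0(u,v)\,y_t(v)$. The \emph{leader} $\ell_t(u)$ of a client $u$
is the candidate in $\Gamma(u)$ with the largest weight $w_t(u,\cdot)$,
where identifiers break ties. The \emph{potential} of $u$ is
\[
  \varphi_t(u)=\frac{\|w_t(u,\cdot)\|_1}{\|w_t(u,\cdot)\|_2}
  \in\big[1,\sqrt N\,\big].
\]

In phase $t$, the candidates first compute a coloring $\chi_t$ of $V$. We
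call $u$ \emph{isolated} in this phase if all
$v\in\Gamma(u)\setminus\{\ell_t(u)\}$ with $\chi_t(v)=\chi_t(\ell_t(u))$
satisfy
\[
  w_t(u,v)<w_t(u,\ell_t(u))/K .
\]
Let $U_t$ be the set of \emph{active} clients, starting from $U_0=U$, and
let $I_t\subseteq U_t$ consist of the isolated ones. A \emph{retirement
rule}, supplied by the application, now selects a set $I'_t\subseteq I_t$
with
\begin{equation}\label{eq:retire}
  \varphi_t(I_t\setminus I'_t)\le 2^{-15}\varphi_t(I_t),
\end{equation}
and we set $U_{t+1}=U_t\setminus I'_t$. Finally, the candidates choose
$y_{t+1}$.

\begin{lemma}\label{lem:isolation}
  The multipliers and the colorings can be chosen deterministically so that
  each $\chi_t$ uses a fixed palette of $O(K^{16})$ colors and so that
  $U_T=\emptyset$ for every retirement rule. Not counting the retirement
  rule, all phases together take $O(\log N)$ rounds on $H$.
\end{lemma}

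The proof takes up the rest of this section. Let $\Phi_t=\varphi_t(U_t)$
and $\Psi_t=N^2/2^t$. We will maintain the invariant
\begin{equation}\label{eq:invariant}
  \Phi_t\le\Psi_t .
\end{equation}
Each client $u$ has two probability distributions on $\Gamma(u)$, which we
extend by zero to $V$:
\[
  \mu_t(u,v)=\frac{w_t(u,v)}{\|w_t(u,\cdot)\|_1},\qquad
  \pi_t(u,v)=\frac{w_t(u,v)^2}{\|w_t(u,\cdot)\|_2^2}.
\]
For an ordered pair of distinct candidates, define
\[
  \omega_t(v,v')=\sum_{u\in U_t}\varphi_t(u)\,\pi_t(u,v)\,\pi_t(u,v').
\]
These values sum to at most $\Phi_t$. For a coloring $\xi$ of $V$, let
$M_t(\xi)$ be their sum over the pairs with $\xi(v)=\xi(v')$. A phase
multiplies every weight by $1$ or $b$. Thus $\varphi_{t+1}\le b\varphi_t$
and $\pi_{t+1}\le b^2\pi_t$. Since $U_{t+1}\subseteq U_t$, every fixed
coloring $\xi$ satisfies
\begin{equation}\label{eq:stable}
  M_{t+1}(\xi)\le b^5M_t(\xi).
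\end{equation}

\subsection{Maintaining the Colorings}

For $i\ge0$, let $q_i=2^{102\cdot2^i}$. Then $q_{i+1}=q_i^2$ and
$\sqrt{q_i}=(2b^5)^{2^i}$. Let $j$ be the least index with
$q_j\ge2^{102}K^4$, and let $h$ be the least index with $h\ge j$ and
$q_h^2\ge N$. Note that $q_j\le(2^{102}K^4)^2$ and $h=O(\log\log N)$.

We maintain colorings $\xi_i\colon V\to\F_{q_i}^2$ for $0\le i\le h$. The
coloring $\xi_h$ encodes the identifiers and never changes. At the start of
phase $t$, we go through $i=h-1,\dots,0$ and \emph{renew} $\xi_i$ if $2^i$
divides $t$. In particular, all of them are computed in phase $0$. We then
set $\chi_t=\xi_j$, which has $q_j^2=O(K^{16})$ colors.

A renewal is one step of the polynomial color reduction of
\cite{Lin92,Kuh09}, in the weighted form of \cite{KS18}. Identify the
$q_i^4$ colors of $\xi_{i+1}$ with the polynomials of degree at most $3$
over $\F_{q_i}$, and let $P_v$ be the polynomial of $v$. Candidate $v$ picks
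an element $x\in\F_{q_i}$ that minimizes
\begin{equation}\label{eq:renew}
  \sum_{v'\,:\;P_{v'}\ne P_v,\ P_{v'}(x)=P_v(x)}\omega_t(v,v'),
\end{equation}
and it sets $\xi_i(v)=(x,P_v(x))$. Only candidates that share a client with
$v$ matter, so this takes $O(1)$ rounds on $H$.

\begin{lemma}\label{lem:colorings}
  Suppose that \eqref{eq:invariant} holds in phases $0,\dots,t$. Then after
  the renewals of phase $t$, we have $M_t(\xi_i)\le\Psi_t/\sqrt{q_i}$ for
  all $0\le i\le h$.
\end{lemma}
\begin{proof}
  We use downward induction on $i$, for all such $t$ at once. For $i=h$,
  the left side is zero. Let $i<h$, and let $s\le t$ be the last phase in
  which $\xi_i$ was renewed, so that $t-s\le2^i-1$.

  Two distinct polynomials of degree at most $3$ agree in at most $3$
  points. By averaging over $x$, the minimum of \eqref{eq:renew} in phase
  $s$ is at most $(3/q_i)\sum_{v'}\omega_s(v,v')$. If $v'$ receives the same
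  new color as $v$, then either $P_{v'}=P_v$ or $v'$ is counted in this
  minimum. So the colorings of phase $s$ satisfy
  \[
    M_s(\xi_i)\le M_s(\xi_{i+1})+\frac{3\Phi_s}{q_i}
    \le\frac{\Psi_s}{\sqrt{q_{i+1}}}+\frac{3\Psi_s}{q_i}
    =\frac{4\Psi_s}{q_i}.
  \]
  Using \eqref{eq:stable}, $\Psi_s=2^{t-s}\Psi_t$, and $4\le2b^5$, we get
  \[
    M_t(\xi_i)\le\frac{4\,(2b^5)^{t-s}}{q_i}\,\Psi_t
    \le\frac{(2b^5)^{2^i}}{q_i}\,\Psi_t=\frac{\Psi_t}{\sqrt{q_i}}.\qedhere
  \]
\end{proof}

\subsection{Choosing the Multipliers}

Let $\theta=2^{-19}$. Call an active client $u$ \emph{spread} if
$\pi_t(u,v)\le\theta$ for all $v$, and let $S_t$ be the set of spread
clients.

\begin{lemma}\label{lem:boost}
  Suppose that \eqref{eq:invariant} holds in phases $0,\dots,t$. In $O(1)$
  rounds on $H$, the candidates can choose $y_{t+1}$ so that
  $\varphi_{t+1}(S_t)\le\big(\frac5{16}+2^{-23}\big)\Psi_t$.
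\end{lemma}
\begin{proof}
  Describe the choice by $X\in\{0,1\}^V$, where $X_v=1$ means that
  $y_{t+1}(v)=b\,y_t(v)$. Let $p=2^{-13}$. For a client $u$, put
  $m_u=\sum_v\mu_t(u,v)X_v$ and $s_u=\sum_v\pi_t(u,v)X_v$. The $1$-norm of
  the weight vector of $u$ grows by a factor of at most $1+bm_u$, and its
  $2$-norm grows by a factor of at least $\max\{1,b\sqrt{s_u}\}$. Hence
  \[
    \frac{\varphi_{t+1}(u)}{\varphi_t(u)}
    \le bm_u+\frac1{\max\{1,b\sqrt{s_u}\}}
    \le bm_u+\frac18+\frac4{p^2}(s_u-p)^2=:f_u(X).
  \]
  For the second inequality, note that $b\sqrt{s_u}\ge8$ if $s_u\ge p/2$,
  and that the last term of $f_u$ is at least $1$ otherwise.

  It thus suffices to make $F(X)=\sum_{u\in S_t}\varphi_t(u)f_u(X)$ small.
  Suppose first that the $X_v$ are independent with $\Pr[X_v=1]=p$. For
  $u\in S_t$, the variable $s_u$ has mean $p$ and variance at most
  $p\sum_v\pi_t(u,v)^2\le p\theta$. Therefore
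  \[
    \E f_u\le bp+\frac18+\frac{4\theta}p=\frac5{16},
    \qquad\text{and so}\qquad \E F\le\frac5{16}\Psi_t .
  \]

  Write $s_u-p=\sum_v\pi_t(u,v)(X_v-p)$ and expand the squares in $F$. Let
  $\widetilde F$ be the result of deleting all terms in $(X_v-p)(X_{v'}-p)$
  with $v\ne v'$ and $\xi_0(v)=\xi_0(v')$. The deleted terms have mean
  zero, so $\E\widetilde F=\E F$. By Lemma~\ref{lem:colorings}, every $X$
  satisfies
  \[
    |F(X)-\widetilde F(X)|\le\frac4{p^2}M_t(\xi_0)
    \le2^{28}\cdot2^{-51}\Psi_t=2^{-23}\Psi_t .
  \]

  We now fix the variables, one color class of $\xi_0$ after another. No
  term of $\widetilde F$ contains two variables of the same class. So the
  expectation of $\widetilde F$ over the later classes, with the earlier
  classes fixed, is a constant plus a sum of functions that each depend on
  one variable $X_v$ of the current class. Candidate $v$ can compute its
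  function from its $2$-hop neighborhood in $H$. All candidates of the class
  minimize their functions simultaneously, which does not increase the
  conditional expectation. After $q_0^2=O(1)$ classes, we have
  $\widetilde F(X)\le\E\widetilde F$, and the lemma follows.
\end{proof}

\subsection{All Clients Retire}

\begin{proof}[Proof of Lemma~\ref{lem:isolation}]
  We prove \eqref{eq:invariant} by induction. It holds for $t=0$ because
  $\Phi_0\le N\sqrt N$. Assume that it holds up to phase $t$. Let $C_t$ be
  the set of active clients that are neither spread nor isolated. Then
  \[
    U_{t+1}\subseteq S_t\cup C_t\cup(I_t\setminus I'_t).
  \]

  Let $u\in C_t$ have leader $\ell$. As $u$ is not spread,
  $\pi_t(u,\ell)>\theta$. As $u$ is not isolated, there is a candidate
  $v\ne\ell$ with $\chi_t(v)=\chi_t(\ell)$ and $\pi_t(u,v)>\theta/K^2$.
  Hence $u$ contributes at least $\varphi_t(u)\theta^2/K^2$ to
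  $M_t(\chi_t)$. Lemma~\ref{lem:colorings} and
  $\sqrt{q_j}\ge2^{51}K^2$ give
  \[
    \varphi_t(C_t)\le2^{38}K^2\,\Psi_t/\sqrt{q_j}\le2^{-13}\Psi_t .
  \]
  We combine this with Lemma~\ref{lem:boost}, with \eqref{eq:retire}, and
  with $\varphi_{t+1}\le b\varphi_t$ to obtain
  \[
    \Phi_{t+1}\le\Big(\frac5{16}+2^{-23}+2^{-13}b+2^{-15}b\Big)\Psi_t
    =\Big(\frac{15}{32}+2^{-23}\Big)\Psi_t\le\Psi_{t+1}.
  \]

  It follows that $\Phi_T\le\Psi_T<1$. Every client has potential at least
  $1$, so $U_T=\emptyset$. The algorithm consists of at most
  $\sum_{i<h}\lceil T/2^i\rceil\le2T+h$ renewals and $T$ applications of
  Lemma~\ref{lem:boost}. Each takes $O(1)$ rounds, on a schedule known to
  all nodes.
\end{proof}

\section{Network Decomposition \& Simulation}\label{sec:decomposition}

\restated{thm:decomposition}{For every $2\le\beta\le n$, a strong
  $\big(O(\log_\beta n),O(\beta\log n)\big)$-decomposition can be computed
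  deterministically in $O(\log^2 n/\log\beta)$ rounds.}

\begin{proof}
  Let $A=\max\{2,\lfloor\beta^{1/33}\rfloor\}$, so that $A^{33}=O(\beta)$
  and $\log A=\Theta(\log\beta)$. Let
  $R=\lceil T\log_Ab\rceil=O(\log_\beta n)$. Every node of $G$ acts both as
  a client and as a candidate. We apply Lemma~\ref{lem:isolation} with
  \[
    \Gamma(u)=\{v:\dist_G(u,v)\le R+1\},\qquad
    w_0(u,v)=A^{-\dist_G(u,v)},\qquad K=A^2 .
  \]
  A round on $H$ takes $O(R)$ rounds on $G$. A node whose client has
  retired remains a candidate and keeps forwarding messages.

  \runin{Construction of the groups}
  Consider phase $t$. Since $w_t(u,u)\ge1$ and all multipliers are at most
  $b^T$, each node is within distance $R$ of its leader. Partition $I_t$
  into \emph{groups} of nodes with the same leader.

  We claim that two groups whose leaders $\ell\ne\ell'$ have
  $\chi_t(\ell)=\chi_t(\ell')$ are not adjacent. Suppose that $u$ and $u'$
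  are neighbors in these groups, with leaders $\ell$ and $\ell'$. Both
  leaders lie in $\Gamma(u)\cap\Gamma(u')$, and
  \[
    w_t(u,\ell')\ge w_t(u',\ell')/A\ge w_t(u',\ell)/A\ge w_t(u,\ell)/A^2 .
  \]
  This contradicts the fact that $u$ is isolated.

  \runin{Construction of the clusters}
  In $O(R)$ rounds, each leader collects the subgraph induced by its group,
  together with the potentials. It then locally runs $11A$ passes of the
  ball carving of \cite{AP90,LS93}, with node weights $\varphi_t$, and
  reports the result to the group.

  A pass starts with the subgraph $J$ induced by the nodes of the group
  that are still unclustered. While $J$ is nonempty, we pick a node $x$ of
  $J$ and the least integer $\rho\ge0$ with
  \[
    \varphi_t\big(B_J(x,\rho+1)\big)\le A\cdot\varphi_t\big(B_J(x,\rho)\big),
  \]
  where $B_J$ denotes balls in $J$. The set $B_J(x,\rho)$ becomes a cluster,
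  and we delete $B_J(x,\rho+1)$ from $J$.

  Each node has weight at least $1$ and the total weight is at most $N^2$.
  Thus $\rho\le2\log_AN$, and every cluster has strong diameter
  $O(\log_\beta n)$. The clusters of one pass are pairwise nonadjacent, and
  they contain at least a $1/A$ fraction of the weight present at the start
  of the pass. After all passes, the unclustered fraction of the weight is
  at most $(1-1/A)^{11A}\le e^{-11}<2^{-15}$. Retiring exactly the clustered
  nodes therefore satisfies \eqref{eq:retire}.

  By Lemma~\ref{lem:isolation}, every node ends up in exactly one cluster.
  A cluster built by leader $\ell$ in pass $k$ of phase $t$ gets the color
  $(t,\chi_t(\ell),k)$. By the claim above, clusters of equal color are not
  adjacent. There are $T\cdot O(A^{32})\cdot11A=O(\beta\log n)$ colors, and
  the number of rounds is $O(R\log N)=O(\log^2 n/\log\beta)$.
\end{proof}

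The main theorem now follows from the simulation argument of \cite{GKM17}.

\restated{thm:main}{For every $r=r(n)\ge1$, we have
  $\SLOCAL(r)\subseteq\LOCAL\big(O(r\log^2 n)\big)$.}

\begin{proof}
  Apply Theorem~\ref{thm:decomposition} with $\beta=2$ to $G^r$, which takes
  $O(r\log^2 n)$ rounds on $G$. Order the nodes by cluster color and then by
  identifier. We execute the \SLOCAL algorithm in this order, one color at a
  time. Different clusters of one color are more than $r$ hops apart, so
  none of them reads a state that another one writes. They can thus be
  handled in parallel. In each cluster, the node with the smallest
  identifier collects the cluster and its $r$-hop neighborhood, runs the
  algorithm on the cluster, and distributes the new states. This takes
  $O(r\log n)$ rounds for each of the $O(\log n)$ colors.
\end{proof}

\section{Conflict-Free Multicoloring \& Local Splitting}

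\begin{proof}[Proof of Theorem~\ref{thm:conflictfree}]
  Apply Lemma~\ref{lem:isolation} to the incidence graph, with the
  hyperedges as clients and the nodes as candidates. Each hyperedge is
  simulated by one of its nodes. Take $w_0\equiv1$ and $K=1$, and retire all
  isolated clients. Node $v$ receives the colors $(t,y_t(v),\chi_t(v))$ for
  $0\le t<T$. The palette has $O(T^2)=O(\log^2 n)$ colors.

  Every hyperedge $e$ is isolated in some phase $t$. Let $\ell$ be its
  leader in that phase. Each other node $v\in e$ has
  $\chi_t(v)\ne\chi_t(\ell)$ or $y_t(v)<y_t(\ell)$. Hence $\ell$ is the only
  node of $e$ with the color $(t,y_t(\ell),\chi_t(\ell))$.
\end{proof}

For local splitting, we let each cluster color itself, as in \cite{GKM17}.
All clusters do this at the same time. We can therefore afford more cluster
colors, which makes the decomposition faster.

\begin{proof}[Proof of Theorem~\ref{thm:splitting}]
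  Let $\beta=\sqrt\delta/\log N$. If $c$ is large enough, then $\beta$
  exceeds any desired constant, and
  $\log\beta=\Theta(\log(\delta/\log^2 n))$. Form a graph on the nodes of
  $B$ by joining any two nodes of $V$ that have a common neighbor in $B$.
  Apply Theorem~\ref{thm:decomposition} to this graph. The neighborhood of
  each $u\in U$ is a clique in it, and so meets at most
  $C=O(\beta\log N)$ clusters.

  Suppose that a cluster contains $m\ge1$ neighbors of $u$ and is colored
  uniformly at random. By Hoeffding's inequality, the numbers of red and
  blue nodes among them differ by more than $\sqrt{2m\ln(4N)}$ with
  probability at most $1/(2N)$. So the cluster has a coloring that obeys
  this bound for all $u$ at once. It finds one by exhaustive search in
  $O(\log_\beta n)$ rounds.

  By the Cauchy--Schwarz inequality, the total difference at $u$ is at most
  \[
    \sqrt{2C\deg(u)\ln(4N)}
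    \le\deg(u)\cdot O\big(\sqrt{\beta/\delta}\,\log N\big)
    =\deg(u)\cdot O\big(\beta^{-1/2}\big).
  \]
  For large $c$, this is at most $2\varepsilon\deg(u)$.
\end{proof}

\section{On the Limits of the Simulation}\label{sec:lower}

In this section, $|\cdot|$ is the Euclidean norm. For an integer $d$, let
$Q=[0,d^2]^d$. The nodes of the graph $G_d$ are the $n_d=(d^3+1)^d$ points
of $Q$ whose coordinates are multiples of $1/d$. Two distinct nodes $u,v$
are adjacent if $|u-v|\le4$. Both lower bounds rest on the next lemma, which
we prove in Section~\ref{sec:longpath}.

\begin{lemma}\label{lem:longpath}
  Let $d$ be sufficiently large and let $D=d^{3/2}/(5120\log d)$. In every
  ordering of $G_d$, some increasing path has endpoints $u,v$ with
  $|u-v|>D$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:ordering}]
  For the upper bound, use Theorem~\ref{thm:decomposition} with $\beta=2$
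  and, as in \cite{GKM17}, order the nodes by cluster color and then by
  identifier. An increasing path visits at most one cluster of each color,
  so its endpoints are at distance $O(\log^2 n)$.

  For the lower bound, take the largest $d$ with $n_d\le n$. Then
  $d=\Theta(\log n/\log\log n)$. Attach a path to one node of $G_d$ to reach
  exactly $n$ nodes. This changes no distance within $G_d$. By
  Lemma~\ref{lem:longpath}, every ordering has an increasing path whose
  endpoints are more than
  $D/4=\Omega\big(\log^{3/2}n/(\log\log n)^{5/2}\big)$ hops apart.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:separation}]
  Consider the following problem. The input $x_v$ of a node $v$ consists of
  its identifier and a bit string. The node must output a positive integer
  $c_v$ and a set $Y_v$. Adjacent nodes must output different integers, and
  \[
    Y_v=\{x_v\}\ \cup\bigcup_{u\text{ adjacent to }v,\ c_u<c_v}Y_u .
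  \]
  These conditions can be verified in one round. An \SLOCAL algorithm
  chooses $c_v$ larger than the integers of all neighbors processed so far.
  The neighbors with smaller integers are then exactly those neighbors, so
  it can also compute $Y_v$ with locality $1$.

  Take the graph from the previous proof with fixed identifiers, and give
  the nodes independent uniform strings of $\lceil3\log n\rceil$ bits.
  Consider an algorithm with at most $D/4$ rounds. For nodes $u,v$ more than
  $D/4$ hops apart, let $\mathcal E_{u,v}$ be the event that $Y_v$ has
  exactly one element with the identifier of $u$, and that this element is
  $x_u$. The output of $v$ is independent of the string of $u$, even with
  shared randomness. Hence $\Pr[\mathcal E_{u,v}]\le n^{-3}$.

  Given a correct output, order the nodes by $c_v$ and break ties
  arbitrarily. Ties occur only between nonadjacent nodes. By induction,
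  $Y_v$ consists of the inputs of the nodes that have an increasing path to
  $v$. By Lemma~\ref{lem:longpath}, some event $\mathcal E_{u,v}$ occurs. So
  the success probability is at most $n^2\cdot n^{-3}=1/n$ on a random
  input, and therefore also on some fixed input.
\end{proof}

\subsection{Two Geometric Tools}

Both of the following facts are standard.

\begin{observation}\label{obs:balls}
  Let $S\subseteq S'\subset\R^d$ be finite and nonempty, and let their
  smallest enclosing balls have centers $z,z'$ and radii $\rho,\rho'$. Then
  $|z-z'|^2\le\rho'^2-\rho^2$.
\end{observation}
\begin{proof}
  The function $f(y)=\max_{s\in S}|y-s|^2$ is the sum of $|y|^2$ and a
  convex function, and $z$ minimizes it. By strong convexity,
  $f(y)\ge f(z)+|y-z|^2$ for all $y$. Now use $f(z)=\rho^2$ and
  $f(z')\le\rho'^2$.
\end{proof}

\begin{observation}\label{obs:unity}
  Let $k\ge2$. Let $(g_i)$ be a family of at most $2^k$ nonnegative
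  $1$-Lipschitz functions on an open subset of $\R^d$, with
  $\max_ig_i\ge1/2$ everywhere. Then the functions
  $\alpha_i=g_i^k/\sum_lg_l^k$ are locally Lipschitz, they sum to $1$, and
  $\sum_i|\nabla\alpha_i|\le8k$ almost everywhere.
\end{observation}
\begin{proof}
  Let $S=\sum_lg_l^k$, so that $S^{1/k}\ge1/2$. This gives the first two
  claims. Lipschitz functions are differentiable almost everywhere. Where
  all $g_i$ are differentiable, the quotient rule and H\"older's inequality
  give
  \[
    \sum_i|\nabla\alpha_i|\le\frac{2k\sum_ig_i^{k-1}}S
    \le\frac{2k\cdot(2^k)^{1/k}S^{1-1/k}}S\le8k.\qedhere
  \]
\end{proof}

\subsection{Every Ordering Has a Long Increasing Path}\label{sec:longpath}

\begin{proof}[Proof of Lemma~\ref{lem:longpath}]
  Let $V$ be the node set of $G_d$. Let $\Past(v)$ be the set of nodes that
  have an increasing path to $v$, including $v$ itself. Assume for
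  contradiction that $|u-v|\le D$ whenever $u\in\Past(v)$.

  Let $z(v)$ be the center and $\tau(v)$ the squared radius of the smallest
  ball that contains $\Past(v)$. Then $0\le\tau(v)\le D^2$ and
  $|z(v)-v|\le D$. If $u$ is an earlier neighbor of $v$, then
  $\Past(u)\subseteq\Past(v)$. By Observation~\ref{obs:balls},
  \begin{equation}\label{eq:holder}
    |z(u)-z(v)|^2\le|\tau(u)-\tau(v)|
    \qquad\text{for all $u,v\in V$ with $|u-v|\le4$.}
  \end{equation}

  \runin{Construction of a Lipschitz map}
  Let $m=d^8$. Partition $[0,D^2]$ into $m$ consecutive intervals of equal
  length, and let $V_j$ be the set of nodes $v$ for which $\tau(v)$ lies in
  the $j$-th interval. Sums over $j$ range over the nonempty $V_j$. In this
  proof, $\dist$ is Euclidean distance and $(a)_+=\max\{a,0\}$.

  The open set $\{x:\dist(x,V)<1/2\}$ contains $Q$. On this set, apply
  Observation~\ref{obs:unity} with $k=8\log d$ to the functions
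  $(1-\dist(x,V_j))_+$. We get functions $\alpha_j$. Next, for each $j$,
  apply the observation on $\Omega_j=\{x:\dist(x,V_j)<3/2\}$, with
  $k=\log n_d$, to the functions $(2-|x-v|)_+$ for $v\in V_j$. We get
  functions $\gamma_{j,v}$. Almost everywhere on the respective domains,
  \begin{equation}\label{eq:gradients}
    \sum_j|\nabla\alpha_j|\le64\log d,\qquad
    \sum_{v\in V_j}|\nabla\gamma_{j,v}|\le8\log n_d\le32\,d\log d .
  \end{equation}
  Define
  \[
    z_j(x)=\sum_{v\in V_j}\gamma_{j,v}(x)\,z(v),\qquad
    Z(x)=\sum_j\alpha_j(x)\,z_j(x),
  \]
  where the $j$-th term of $Z$ is zero outside $\Omega_j$. Since $\alpha_j$
  already vanishes when $\dist(x,V_j)\ge1$, the map $Z$ is locally
  Lipschitz, and thus Lipschitz on $Q$. The point $Z(x)$ is a convex
  combination of points $z(v)$ with $|v-x|<2$. Hence, for large $d$,
  \begin{equation}\label{eq:displacement}
    |Z(x)-x|\le D+2\le d^2/4\qquad\text{for all }x\in Q.
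  \end{equation}

  \runin{The Jacobian is small}
  Fix $x\in Q$ at which all of the functions $\alpha_j$ and $\gamma_{j,v}$
  that are defined at $x$ are differentiable and satisfy
  \eqref{eq:gradients}. Almost every $x$ has this property. Let
  $J=\{j:\alpha_j(x)>0\}$. A nonnegative function has gradient zero wherever
  it vanishes and is differentiable. So the Jacobian matrix is
  \[
    Z'(x)=L+E,\qquad
    L=\sum_{j\in J}z_j(x)\,\nabla\alpha_j(x)^{\top},\qquad
    E=\sum_{j\in J}\alpha_j(x)\,z_j'(x).
  \]
  For the same reason, only nodes $v$ with $|v-x|<2$ contribute to $z_j(x)$
  and to $z_j'(x)$. Inequality \eqref{eq:holder} applies to any two such
  nodes.

  We first bound $E$. For $j\in J$, choose $v_j\in V_j$ with $|v_j-x|<2$.
  The gradients $\nabla\gamma_{j,v}$ sum to zero, so
  $z_j'(x)=\sum_v(z(v)-z(v_j))\,\nabla\gamma_{j,v}(x)^{\top}$. In each
  nonzero term, \eqref{eq:holder} gives $|z(v)-z(v_j)|\le D/\sqrt m$. Thus
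  the operator norm of $E$ satisfies
  \begin{equation}\label{eq:error}
    \|E\|\le\frac D{d^4}\cdot32\,d\log d\le\frac1{20}.
  \end{equation}

  We next bound the singular values $\sigma_1(L)\ge\dots\ge\sigma_d(L)$. Fix
  $l\in\{1,\dots,d\}$ and let $i=\lceil l/2\rceil$. Split $\{1,\dots,m\}$
  into $i$ blocks, each of at most $2m/i$ consecutive indices. If
  $j,j'\in J$ lie in the same block, then \eqref{eq:holder} and convexity
  give
  \[
    |z_j(x)-z_{j'}(x)|\le D\sqrt{2/i}\le2D/\sqrt l .
  \]
  In each block that meets $J$, choose one of these vectors as a
  representative. Let $L_0$ be obtained from $L$ by replacing every $z_j(x)$
  with the representative of its block. The row space of $L_0$ is contained
  in the span of the $i$ blockwise sums of the gradients
  $\nabla\alpha_j(x)$. These sums add up to zero, so $L_0$ has rank at most
  $i-1$.

  The sum of the singular values is a norm, and it equals $|a|\,|a'|$ on a
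  matrix $a\,a'^{\top}$. By \eqref{eq:gradients}, the singular values of
  $L-L_0$ therefore sum to at most $(2D/\sqrt l)\cdot64\log d$. By Weyl's
  inequality and $l-i+1\ge l/2$,
  \[
    \sigma_l(L)\le\sigma_{l-i+1}(L-L_0)
    \le\frac2l\cdot\frac{128\,D\log d}{\sqrt l}
    =\frac1{20}\Big(\frac dl\Big)^{3/2}.
  \]
  With \eqref{eq:error}, we get $\sigma_l(Z'(x))\le\frac1{10}(d/l)^{3/2}$.
  Multiplying over $l$ and using $d^d/d!\le e^d$ yields
  \begin{equation}\label{eq:det}
    |\det Z'(x)|\le\big(e^{3/2}/10\big)^d<2^{-d}.
  \end{equation}

  \runin{The image is large}
  Let $y\in[d^2/4,\,3d^2/4]^d$. By \eqref{eq:displacement}, the continuous
  map $x\mapsto y+x-Z(x)$ sends $Q$ into $Q$. By Brouwer's theorem it has a
  fixed point $x$, and then $Z(x)=y$. Hence
  $\operatorname{vol}Z(Q)\ge2^{-d}\operatorname{vol}Q$. On the other hand,
  the area formula for Lipschitz maps and \eqref{eq:det} give
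  \[
    \operatorname{vol}Z(Q)\le\int_Q|\det Z'(x)|\,\mathrm dx
    <2^{-d}\operatorname{vol}Q .
  \]
  This contradiction proves the lemma.
\end{proof}

\end{document}
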